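\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{tcolorbox}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\defeq{\stackrel{\mathrm{def}}{=}}
\newcommand{\etal}{\textit{et al}.\ }
\newcommand{\topcup}{\mathsf{top}}
\newcommand{\turn}{\mathtt{turn}}
\newcommand{\route}{\mathtt{route}}
\newcommand{\repair}{\mathtt{repair}}

\begin{document}
\sloppy

\title{Fully Dynamic Densest Subgraph in\\ Near-Logarithmic Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $(1-\epsilon)$-approximate densest subgraph can be maintained deterministically, under edge insertions and deletions, in $O(\log n\log\log n)$ worst-case time per update for every fixed $\epsilon$. The dependence on $\epsilon$ is $\epsilon^{-3}$, up to factors of $\log(1/\epsilon)$. Sawlani and Wang [STOC '20] needed $O(\epsilon^{-6}\log^4 n)$ time, and every later worst-case bound is at least $\epsilon^{-6}\log^3 n$. We work with the dual load balancing problem and let each vertex play a cup game on its incident edges. The backlog of this game is doubly logarithmic in $n$, whatever the degree of the vertex.

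A variant takes $O(\epsilon^{-2}\log n)$ worst-case time and is accurate whenever the density is at least a constant times $\epsilon^{-1}\log n$. We also maintain an orientation of out-degree $O(\alpha)$, where $\alpha$ is the current arboricity, in $O(\log n\log\log n)$ worst-case time. This improves on $O(\log^3 n\log\alpha)$, and answers a question of Brodal and Fagerberg [WADS '99] up to the factor $\log\log n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

When a large network changes one edge at a time, recomputing its statistics after each change is out of the question. A dynamic algorithm repairs its previous solution instead. The strongest guarantee it can offer is a deterministic bound on the time of every single update. Such a bound excludes occasional long delays, and it remains valid when the updates depend on earlier answers.

We study this guarantee for the \emph{densest subgraph problem} (DSP). In an undirected graph $G=\langle V,E\rangle$, let $E(S)$ be the set of edges with both endpoints in $S\subseteq V$. The task is to find a set attaining
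\[
\rho_G^*\defeq\max_{\emptyset\ne S\subseteq V}\rho_G(S),\qquad\text{where }\rho_G(S)\defeq\frac{|E(S)|}{|S|}.
\]
In graph mining, DSP is a standard way to look for communities. In theory, its interest comes largely from its dual, which asks for an orientation of the edges with small maximum out-degree. Such orientations underlie many dynamic algorithms for sparse graphs.

\subsection{Background and related work}

A \emph{fully dynamic $(1-\epsilon)$-approximation algorithm} for DSP processes edge insertions and deletions, and answers a query with a number between $(1-\epsilon)\rho_G^*$ and $\rho_G^*$.

The static problem is solved exactly by maximum flow \cite{Gol84} or linear programming \cite{Cha00}, and approximately in $O(\epsilon^{-2}m\log n)$ time \cite{BGM14}. Maintaining the exact value requires polynomial time per operation under the OMv conjecture \cite{HKNS15}.

Bhattacharya \etal\cite{BHNT15} maintained a $(1/4-\epsilon)$-approximation in polylogarithmic amortized time. Sawlani and Wang \cite{SW20} reached the factor $1-\epsilon$, with worst-case update time $O(\epsilon^{-6}\log^4 n)$. Chekuri and Quanrud \cite{CQ22} lowered this to $O(\epsilon^{-6}\log^3 n\log\log n)$, and Chekuri \etal\cite{CCH24} obtained $O(\epsilon^{-6}\log^3 n\log\rho_G^*)$. These are the best worst-case bounds we know of. Amortized bounds are much smaller: $O(\epsilon^{-4}\log^2 n)$ in \cite{CQ22}, and $O(\epsilon^{-5}\log n)$ in recent work of De Man \etal\cite{DDGW26}.

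The same gap appears for orientations. Brodal and Fagerberg \cite{BF99} maintained out-degree $O(\alpha)$ in graphs of arboricity at most $\alpha$ in $O(\alpha+\log n)$ amortized time, and asked for comparable worst-case bounds. The amortized dependence on $n$ has since dropped to $\log\log n$ \cite{HW26}, and then to any fixed iterate of the logarithm \cite{DENS26}. In the worst case, logarithmic time is known for out-degree $O(\alpha+\log n)$ \cite{BB20}; see also \cite{KKPS14,DENS26}. For out-degree $O(\alpha)$ the best bound is $O(\log^3 n\log\alpha)$ \cite{CCH24}. Marques Domingues \etal\cite{DNS26} single out $O(\log n)$ worst-case time at constant arboricity as the central open question, and achieve it with randomization on $K_{2,t}$-minor-free graphs.

\subsection{Our results}

Our main result brings the worst-case update time for DSP to within a factor $\log\log n$ of the best amortized bound, with a better dependence on $\epsilon$.

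\begin{restatable}{theorem}{thmdynamic}\label{thm:dynamic}
For every $0<\epsilon\le 1/2$, there is a deterministic fully dynamic $(1-\epsilon)$-approximation algorithm for the densest subgraph problem on $n$-vertex graphs, with $O(1)$ worst-case query time and worst-case update time
\[
O\!\left(\epsilon^{-3}\log\frac1\epsilon\cdot\log n\cdot\log\frac{\log n}{\epsilon}\right).
\]
On request, it lists a set $S$ with $\rho_G(S)\ge(1-\epsilon)\rho_G^*$ in $O(|S|)$ time.
\end{restatable}

The natural target for fixed $\epsilon$ is $O(\log n)$. We do not reach it on all graphs, and we prove no lower bound. We do reach it once the density is logarithmic.

\begin{restatable}{theorem}{thmdense}\label{thm:dense}
There is an absolute constant $C$ such that, for every $0<\epsilon\le1/2$, the following holds. A deterministic algorithm with worst-case update time $O(\epsilon^{-2}\log n)$ gives the query guarantees of Theorem~\ref{thm:dynamic} at every moment at which $\rho_G^*\ge C\epsilon^{-1}\log n$.
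\end{restatable}

Rounding the dual solution behind Theorem~\ref{thm:dynamic} gives an explicit orientation.

\begin{restatable}{theorem}{thmorient}\label{thm:orient}
There is a deterministic fully dynamic algorithm that maintains an orientation of an $n$-vertex graph with maximum out-degree $O(\alpha)$, where $\alpha$ is the current arboricity, in $O(\log n\log\log n)$ worst-case time per update.
\end{restatable}

\subsection{Organization}

Section~\ref{sec:prelims} fixes the model and recalls the dual of DSP. Section~\ref{sec:dynamic} proves Theorem~\ref{thm:dynamic}. Sections~\ref{sec:dense} and~\ref{sec:orient} prove Theorems~\ref{thm:dense} and~\ref{thm:orient}.

\section{Preliminaries}\label{sec:prelims}

The graph is simple, has a fixed set of $n\ge3$ vertices, and starts with no edges. We use a word RAM with words of $\Omega(\log(n/\epsilon))$ bits. Our data structures take $n\cdot\mathrm{poly}(\log n,\epsilon^{-1})$ time to initialize, and $(m+n)\cdot\mathrm{poly}(\log n,\epsilon^{-1})$ space when there are $m$ edges. We write $z_+\defeq\max(z,0)$.

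From now on, $1/\epsilon$ is an integer and $\epsilon\le1/200$. We prove an approximation factor $1-O(\epsilon)$, and the theorems follow by rescaling $\epsilon$.

\subsection{The dual problem}

The dual of Charikar's linear program \cite{Cha00} divides each edge between its endpoints so as to minimize the largest load.
\begin{center}
\begin{tcolorbox}[width=0.72\linewidth]
\centering $\textsc{Dual}(G)$
\[
\begin{array}{lll}
\text{minimize} & D &\\
\text{subject to} & f_e(u)+f_e(v)=1, & \forall e=uv\in E\\
& \sum_{e\ni v}f_e(v)\le D, & \forall v\in V\\
& f\ge0. &
\end{array}
\]
\end{tcolorbox}
\end{center}
Adding up the loads in a set $S$ gives $|E(S)|\le D|S|$. So a feasible solution bounds $\rho_G^*$ from above, while any vertex set bounds it from below. We maintain a nearly feasible solution and a vertex set whose bounds nearly agree.

\section{Fully Dynamic Algorithm}\label{sec:dynamic}

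\subsection{Intuition and overview}

We start from the framework of \cite{KKPS14,SW20,CQ22,CCH24}. Each edge carries $b$ units of load. Each vertex has a level, and its capacity grows by a factor $1+\Theta(1/N)$ per level, where $N\approx\epsilon^{-2}\log n$. Load is kept away from the higher endpoint of an edge, and a vertex re-examines its load in round-robin order as it rises. Some set of high vertices is then dense. In the earlier worst-case algorithms the level is determined by an integral load, which forces $b=\Omega(N)$. Each unit may then travel through $\Omega(N)$ vertices and examine $\Omega(N)$ edges at each, for a total of at least $N^3$.

We let a unit of load shrink as it travels. Each constant-time round-robin step at a vertex absorbs $1/N$ of it, so about $N$ such steps suffice over the whole journey. The difficulty is that the size of this \emph{packet} no longer matches the amount that should leave along a given edge. We cannot afford to split the packet, because every piece might descend a long path of its own.

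We therefore never split it. Leftover load stays on the edges, as \emph{water} in \emph{cups}. A packet that arrives at $v$ is poured into one cup of $v$, and it continues from a fullest cup of $v$. This is a cup game, a deamortization tool that goes back to \cite{DS87,LO88} and was used for orientations by Berglin and Brodal \cite{BB20}. Its backlog is logarithmic in the number of cups, which is $\Theta(\log n)$ at a vertex of large degree. The main step, in Section~\ref{subsec:water}, shows that a vertex of capacity $c$ only ever has $O(Nc)$ water in play. The backlog is then $O(\log N)$, apart from a negligible remainder, and $b=O(\epsilon^{-1}\log N)$ suffices.

Deletions need a different treatment. They leave vertices with too little load, which threatens only the lower bound on the density. That bound is a sum over all vertices above some level, so it is enough for these vertices to be nearly full on average. Section~\ref{subsec:deficit} shows that a fixed number of repair steps per update ensures this, if they are always spent on the highest deficient vertex. The rule resembles highest-label push--relabel \cite{GT88}.

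Finally, a packet could descend through $\Theta(N\log\rho_G^*)$ levels. We stop it with \emph{floors}, which are levels that packets never cross. A floor spoils the approximation just above it, so we run two copies with staggered floors.

\subsection{Sufficiency of three conditions}

Set
\[
N\defeq\lceil\epsilon^{-2}\ln n\rceil,\quad
P\defeq\lceil N\ln(1/\epsilon)\rceil,\quad
h\defeq1+16\lceil\log_2(3N\epsilon^{-14})\rceil,\quad
b\defeq 8h/\epsilon .
\]
Note that $h=O(\log N)$. The \emph{capacity} $c_j$ of level $j$ is given by
\[
c_0\defeq b/8,\qquad R_j\defeq\lceil5c_j\rceil,\qquad c_{j+1}\defeq c_j+R_j/N .
\]
Thus $c_0\ge1/\epsilon$ and $1+5/N\le c_{j+1}/c_j\le1+6/N$. It follows that
\begin{equation}\label{eqn:growth}
c_{j'}\ge c_j/\epsilon\ \text{ for } j'\ge j+P/2,\qquad\text{and}\qquad c_{j+2P}\le\epsilon^{-13}c_j .
\end{equation}
The set of \emph{floors} is either $\{P,3P,5P,\dots\}$ or $\{2P,4P,6P,\dots\}$. We fix one choice until Section~\ref{subsec:overall}. The \emph{band} of level $j$ is the number of floors that are at most $j$. A band consists of at most $2P$ levels.

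Each vertex $v$ has a level $\ell(v)\ge0$, initially $0$, and the band of $v$ is the band of its level. Let $V_i\defeq\{v:\ell(v)\ge i\}$, and let $L$ be the largest level of a vertex.

For each edge $e$ at $v$, the vertex $v$ has an integral number $x_e(v)$ of \emph{coins}, and a cup $(e,v)$ containing an amount $\delta_e(v)\ge0$ of water. We call $x_e(v)+\delta_e(v)$ the \emph{share} of $v$ in $e$. Between updates, the two shares of an edge add up to $b$. Define
\[
K(v)\defeq\sum_{e\ni v}x_e(v),\qquad W_y(v)\defeq\sum_{e\ni v}(\delta_e(v)-y)_+ .
\]
So $K(v)$ counts the coins of $v$, and $W_y(v)$ is its water above height $y$.

\begin{definition}
A state is \emph{sound} if it satisfies the following conditions.
\begin{itemize}\itemsep=0pt
\item[(S1)] Every vertex has $K(v)+W_h(v)\le(1+3\epsilon)c_{\ell(v)}$.
\item[(S2)] For every $i\ge1$, we have $\sum_{v\in V_i}K(v)\ge c_i\big(|V_i|-4\epsilon|V_{i-1}|\big)$.
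\item[(S3)] If $i\ge7$ and no floor lies in $(i-P/2,i]$, then every $v\in V_i$ has at most $3\epsilon c_i$ coins on edges outside $E(V_{i-7})$.
\end{itemize}
\end{definition}

Let $J\defeq7\lceil2\epsilon^{-1}\ln n\rceil$, so that $J\le15\epsilon N\le P/2$. Part (ii) below is the level-set argument of \cite{KKPS14,SW20}.

\begin{theorem}\label{thm:sound}
In a sound state, the following hold.
\begin{itemize}\itemsep=0pt
\item[(i)] $b\rho_G^*\le(1+4\epsilon)c_L$. If $G$ has an edge, then $L\ge J$.
\item[(ii)] Suppose that $J\le j\le L$ and no floor lies in $(j-P,j]$. Then some $i\in\{j,j-7,\dots,j-J+7\}$ has $|V_{i-7}|\le(1+\epsilon)|V_i|$, and every such $i$ satisfies
\[
b\,\rho_G(V_{i-7})\ge(1-100\epsilon)c_j .
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) Adding up the shares of the edges inside a set $S$ and using (S1),
\[
b|E(S)|\le2h|E(S)|+\sum_{v\in S}\big(K(v)+W_h(v)\big)\le\frac{\epsilon b}{4}|E(S)|+(1+3\epsilon)c_L|S| .
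\]
This gives the first claim. If $G$ has an edge, then $\rho_G^*\ge1/2$, so $c_L\ge2c_0>e^{90\epsilon}c_0\ge c_J$.

(ii) If no such $i$ existed, we would have $|V_{j-J}|>(1+\epsilon)^{J/7}\ge n$. Given such an $i$, conditions (S2) and (S3) show that the number of coins on edges of $E(V_{i-7})$ is at least
\[
c_i\big(|V_i|-4\epsilon|V_{i-1}|-3\epsilon|V_i|\big)\ge(1-8\epsilon)c_i|V_{i-7}| .
\]
An edge has at most $b$ coins, and $c_i\ge(1-6J/N)c_j\ge(1-90\epsilon)c_j$.
\end{proof}

\subsection{Data structure for coins and cups}

Each vertex $v$ keeps its coins in a queue. It also keeps a counter $r(v)$ and, for every band $k$, a counter $a_k(v)\in\{0,\dots,N-1\}$. All counters start at $0$. Whenever a coin of $e$ is put at the back of the queue of $v$, we record $\lambda_e(v)\gets\ell(v)$.

A cup is \emph{wet} if it holds at least $1$, and \emph{dry} otherwise. There are two basic moves.
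\begin{itemize}\itemsep=0pt
\item To \emph{pour} into a cup of $e=uv$ is to add water to it, and to set its \emph{stamp} to $\min(\ell(u),\ell(v))$.
\item A vertex \emph{mints} from a wet cup of an incident edge $e$ by removing one unit of water and putting a new coin of $e$ at the back of its queue.
\end{itemize}
A vertex $v$ \emph{has room} if $K(v)\le c_{\ell(v)}-1$. Let $\topcup(v)$ be the largest value of $\min(\lfloor\delta_e(v)\rfloor,h+1)$ over the wet cups of $v$ whose stamps lie in the band of $v$. If there is no such cup, $\topcup(v)=0$.

Insertions use the next two operations. A \emph{turn} is one round-robin step. Normally it trades the oldest coin for a new one, but once in $N$ turns it adds a coin.

\begin{tcolorbox}
\textbf{Operation} $\turn(v,e)$. Let $j=\ell(v)$, and let $k$ be the band of $v$.
\begin{itemize}\itemsep=0pt
\item[(T1)] Increase $r(v)$ by $1$.
\item[(T2)] If $r(v)=R_j$ and $j+1$ is a floor, mint from $(e,v)$ and go to (T5).
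\item[(T3)] Increase $a_k(v)$ by $1$ modulo $N$. If it becomes $0$, mint from $(e,v)$ and go to (T5).
\item[(T4)] Take the coin at the front of the queue, and let $g=vu$ be its edge. If $u$ is in a lower band than $v$, move the coin to the back. Otherwise mint from $(e,v)$, and \emph{melt} the front coin: remove it and pour $1$ into $(g,v)$.
\item[(T5)] If $r(v)=R_j$, then $v$ \emph{rises}: set $\ell(v)\gets j+1$ and $r(v)\gets0$.
\end{itemize}
\end{tcolorbox}

\begin{tcolorbox}
\textbf{Operation} $\route(v,e,\mu)$. A packet of size $\mu\le1$ arrives at $v$ along $e$.
\begin{itemize}\itemsep=0pt
\item[(R1)] Pour $\mu$ into $(e,v)$. If this cup is dry, stop. If $v$ has room, mint from $(e,v)$ and stop.
\item[(R2)] If $\topcup(v)<2$, call $\turn(v,e)$ and stop.
\item[(R3)] Let $(g,v)$, with $g=vu$, be a cup attaining $\topcup(v)$. If $\ell(u)<\ell(v)$, the packet \emph{hops}: remove $\mu$ from $(g,v)$ and continue with $\route(u,g,\mu)$.
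\item[(R4)] Otherwise, if $v$ has room, mint from $(g,v)$ and stop.
\item[(R5)] Otherwise call $\turn(v,g)$ and decrease $\mu$ by $1/N$. Stop if $\mu=0$, if $v$ has entered a new band, or if $\topcup(v)<2$. In all other cases go to (R3).
\end{itemize}
\end{tcolorbox}

Stopping a packet, or decreasing $\mu$, removes no water from the cups. Observe also that a turn happens only at a vertex without room, so the queue in (T4) is not empty.

A vertex $v$ is \emph{starved} if $\ell(v)\ge1$ and $K(v)\le c_{\ell(v)-1}-2$. A starved vertex either collects coins or descends. An edge $e=vu$ \emph{blocks} a vertex $v$ of level $j$ if one of the following holds.
\begin{itemize}\itemsep=0pt
\item[(B1)] $x_e(v)>0$ and $\lambda_e(v)>j$.
\item[(B2)] The cup $(e,v)$ is wet with stamp at least $j-6$, or the cup $(e,u)$ is wet with stamp at least $j$.
\item[(B3)] Either $x_e(u)>2x_e(v)$ and $\lambda_e(u)\ge j+1$, or $x_e(u)>0$ and $\lambda_e(u)\ge j+4$.
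\end{itemize}
The first alternative in (B3) makes a descending vertex hold a constant fraction of each edge that it will be charged for. The smooth edge splitting of \cite{DDGW26} has a similar effect.

\begin{tcolorbox}
\textbf{Operation} $\repair()$. If no vertex is starved, do nothing. Otherwise let $v$ be a starved vertex of maximum level.

\smallskip
If no edge blocks $v$, then $v$ \emph{descends}: set $\ell(v)\gets\ell(v)-1$ and $r(v)\gets0$. Otherwise take a blocking edge $e=vu$, and apply the first case that fits.
\begin{itemize}\itemsep=0pt
\item If (B1) holds, set $\lambda_e(v)\gets\ell(v)$.
\item If (B2) holds, $v$ mints from a cup that satisfies (B2).
\item If $e$ has a wet cup, $v$ mints from it.
\item Otherwise $v$ \emph{pulls}: remove a coin of $e$ from $u$, and put a new coin of $e$ at the back of the queue of $v$.
\end{itemize}
\textbf{Operation} $\mathtt{insert}(e)$. Create $e$ with no coins and no water. Repeat $b$ times: call $\route(v,e,1)$, where $v$ is currently an endpoint of $e$ of minimum level. Then call $\repair$ $6bN$ times.

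\smallskip
\textbf{Operation} $\mathtt{delete}(e)$. Remove $e$ with its coins and water. Then call $\repair$ $6bN$ times.
\end{tcolorbox}

A \emph{stay} of a vertex is a maximal period during which its level is constant.

\begin{lemma}\label{lem:inv}
The following hold throughout, for every vertex $v$ and edge $e=vu$.
\begin{itemize}\itemsep=0pt
\item[(a)] $K(v)\le(1+2\epsilon)c_{\ell(v)}$.
\item[(b)] If a stay of $v$ ends with a rise, then every coin that $v$ has at its end was put at the back of the queue during that stay. If $x_e(v)>0$, then $|\lambda_e(v)-\ell(v)|\le1$.
\item[(c)] The stamp of a wet cup of $e$ is at most $\min(\ell(u),\ell(v))$. Every pour into a cup of $v$ gives it a stamp in the band of $v$.
\item[(d)] When $v$ gets a new coin of $e$, we have $\ell(u)\ge\ell(v)-6$. When the share of $v$ in $e$ increases, we have $\ell(u)\ge\ell(v)$.
\item[(e)] If $x_e(v)>0$ just after a descent of $u$, then $\ell(u)\ge\ell(v)-5$.
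\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $j$ and $k$ be the level and band of $v$. We claim that
\[
K(v)+a_k(v)/N\le c_j+r(v)/N+1+2k .
\]
Outside turns, $v$ gains a coin only when it has room, and afterwards $K(v)\le c_j$. After a descent, $K(v)$ is also at most the new capacity. In both cases the claim holds. A turn that stays in the band adds exactly $1/N$ to each side, since $c_{j+1}=c_j+R_j/N$. A turn that enters a new band adds less than $2$ on the left and more than $2$ on the right. This proves the claim. Now $r(v)/N\le\epsilon c_j$. Also $j\ge kP$, so \eqref{eqn:growth} gives $1+2k\le\epsilon^{-k}\le\epsilon c_j$.

(b) A stay at level $j$ that ends with a rise contains $R_j$ turns. At least $R_j-R_j/N-2\ge2c_j$ of them execute (T4), and by (a) the queue had at most $2c_j$ coins when the stay began. This proves the first claim. Hence all edges with $x_e(v)>0$ have $\lambda_e(v)=j$ when $v$ rises from $j$. By (B1), they have $\lambda_e(v)\le j$ when $v$ descends from $j$. The second claim follows by induction.

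(c) The first claim holds after a pour, and (B2) prevents any descent that would violate it. In (R1), $v$ is an endpoint of minimum level. In (T4), a coin is melted only if the other endpoint is not in a lower band. This gives the second claim.

(d) Within $\route$, the vertex $v$ mints or increases its share only on edges of which it is an endpoint of minimum level. Within $\repair$, (B3) implies $\ell(u)\ge\ell(v)$ by (b), and so does the second alternative of (B2) by (c). Under the first alternative of (B2), $v$ mints from its own cup. Its share is then unchanged, and $\ell(u)\ge\ell(v)-6$ by (c).

(e) If $u$ descends from level $j$ while $x_e(v)>0$, then $\lambda_e(v)\le j+3$ by (B3). So $\ell(v)\le j+4$ by (b).
\end{proof}

\begin{lemma}\label{lem:close}
Condition (S3) always holds.
\end{lemma}

\begin{proof}
Fix $i$ as in (S3), and $v\in V_i$. Suppose that there is a floor at most $i$, and let $\phi\le i-P/2$ be the largest one. Call a coin of $v$ \emph{old} if it existed at the end of the last stay of $v$ at level $\phi+5$. By Lemma~\ref{lem:inv}(a) and \eqref{eqn:growth}, there are at most $3c_\phi\le3\epsilon c_i$ old coins. If there is no such floor, no coin is old.

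Consider a coin of $v$ that is not old, on an edge $vu$. If $\phi$ exists, then $\ell(v)\ge\phi+6$ during the life of the coin, so $\ell(u)\ge\phi$ by Lemma~\ref{lem:inv}(d,e). In either case, (T4) never moves this coin to the back while $\ell(v)\le i$. By Lemma~\ref{lem:inv}(b), the coin survives a rise of $v$ from a level below $i$ only if it was created in the stay that this rise ends. So it survives at most one such rise.

The quantity $\min(\ell(v),i)-\ell(u)$ is at most $6$ when the coin is created, and after each descent of $u$. Otherwise it grows only when $v$ rises from a level below $i$. Hence it is at most $7$, and $u\in V_{i-7}$.
\end{proof}

\subsection{Bounding the water}\label{subsec:water}

We now prove (S1). First we bound the water above height $1$ independently of the degree. A rising vertex gains such water slowly, and a descent undoes almost all of the gain made at higher levels.

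\begin{lemma}\label{lem:total}
At all times, $W_1(v)\le3Nc_{\ell(v)+1}$.
\end{lemma}

\begin{proof}
We prove two claims.

\medskip\noindent
\emph{During a stay at level $j$, $W_1(v)$ grows by at most $2R_j+1$.}
Only pours increase $W_1(v)$, each by at most $1$. Suppose a packet visits $v$ without causing a turn. Then its cup stays dry, or $v$ mints from that cup, or the packet takes its size out of a cup holding at least $2$. So the visit causes no net increase. For any other visit, charge the pour in (R1) to its first turn. The stay has at most $R_j$ turns, and each melts at most one coin. The extra $1$ accounts for a visit in progress.

\medskip\noindent
\emph{If $v$ descends to level $j\ge1$ at time $t$, and $t_1$ is the time just after its last rise to level $j$, then $W_1(v)$ at time $t$ is at most $W_1(v)+K(v)$ at time $t_1$.}
Between $t_1$ and $t$ we have $\ell(v)\ge j$. Let $(e,v)$, with $e=vu$, be wet at time $t$. By (B2), its stamp is at most $j-6$. Say that $u$ is \emph{low} when $\ell(u)\le j-6$. Call a pour into $(e,v)$ after $t_1$ low if $u$ is low at that moment, and high otherwise. A high pour gives a stamp of at least $j-5$. By Lemma~\ref{lem:inv}(e), $x_e(v)=0$ whenever $u$ becomes low. By Lemma~\ref{lem:inv}(d), the share of $v$ in $e$ does not grow while $u$ is low. In particular, every low pour melts a coin.

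There is no high pour. If there were one, the final stamp would force some high pour to be followed, as the next pour into this cup, by a low one. Consider the last moment between the two at which $u$ became low. Then $x_e(v)=0$, and the cup is dry by Lemma~\ref{lem:inv}(c). So the share of $v$ is below $1$ from this moment until the low pour. But then there is no coin to melt.

Now consider the quantity that equals $\delta_e(v)+x_e(v)$ while $u$ is low, and $\delta_e(v)$ otherwise. Without high pours, it never increases. So $\delta_e(v)$ at time $t$ is at most $\delta_e(v)+x_e(v)$ at time $t_1$, where an edge inserted later counts as $0$. Summing over the cups that are wet at time $t$ proves the claim.

\medskip
A stay at level $0$ begins with no wet cups, by (B2). Also $K(v)\le2c_j\le R_j-1$ at level $j$. By induction on time, the two claims give $W_1(v)\le3\sum_{i<j}R_i$ just after a rise to level $j$, and $W_1(v)\le3\sum_{i\le j}R_i$ throughout any stay at level $j$. The last bound equals $3N(c_{j+1}-c_0)$.
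\end{proof}

Next we use the greedy choice in (R3) to show that the water thins out geometrically with height. The halving argument is a standard one for cup games, adapted here to bands.

\begin{lemma}\label{lem:height}
Between updates, $W_h(v)\le\epsilon c_{\ell(v)}$. Hence (S1) holds.
\end{lemma}

\begin{proof}
Divide time into \emph{events}: executions of one of the steps (R1)--(R5), calls to $\repair$, and removals of edges. Fix $v$. Let $W_y^k$ be the part of $W_y(v)$ that comes from cups with stamps in bands $0,\dots,k$. Let $\overline W_y^k$ be its supremum over all moments between events, and put $\overline W_y^{-1}=0$.

Let $D_k=3Nc_{\phi_k}$, where $\phi_k$ is the first level of band $k+1$. While $v$ is in a band at most $k$, Lemma~\ref{lem:total} gives $W_1^k\le D_k$. The turn that takes $v$ into a higher band pours nothing, and by Lemma~\ref{lem:inv}(c), $W_1^k$ does not grow while $v$ is there. So $\overline W_1^k\le D_k$. We will show that
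\begin{equation}\label{eqn:halving}
\overline W_y^k\le\overline W_y^{k-1}+\tfrac14\overline W_{y-16}^k\qquad\text{for all integers }17\le y\le h .
\end{equation}

Fix $k$ and $y$. By Lemma~\ref{lem:inv}(c), a pour never lowers the stamp of a wet cup. So a pour increases $W_y^k$ by at most the amount poured. Call a moment \emph{tall} if $v$ has a cup with stamp in band $k$ that holds at least $y+1$. Let $\mu^*$ be the size of the packet if one is at $v$ and $v$ is in band $k$, and $0$ otherwise. A packet counts as being at $v$ from the end of (R1) until it hops or stops. Define
\[
X\defeq W_y^k-\mu^*-a_k(v)/N,\qquad\text{so that}\qquad X\le W_y^k\le X+2 .
\]
We claim that an event which begins and ends at tall moments does not increase $X$. Repairs and edge removals only remove water. At a tall moment, $v$ is in band $k$ or higher. If it is higher, then $\mu^*$ and $a_k(v)$ are unchanged and $W_y^k$ does not grow. So consider a step of $\route$ at $v$ while $v$ is in band $k$. Then $\topcup(v)\ge y+1$. Hence the test in (R2) fails, and the cup chosen in (R3) holds at least $y+1$.
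\begin{itemize}\itemsep=0pt
\item If the packet stops in (R1), then $W_y^k$ does not grow. If it continues, $W_y^k$ grows by at most $\mu$, and $\mu^*$ grows by $\mu$.
\item A hop decreases both $W_y^k$ and $\mu^*$ by $\mu$.
\item A mint in (R4), or a turn that enters a new band, decreases $W_y^k$ by $1$ and $\mu^*$ by at most $1$.
\item Any other turn decreases $\mu^*$ by exactly $1/N$, since $\topcup(v)\ge2$ afterwards. Either $a_k(v)$ grows by $1$ and $W_y^k$ does not grow, or $a_k(v)$ drops by $N-1$ and $W_y^k$ drops by $1$.
\end{itemize}
This proves the claim.

Take any moment $t$, and let $t'\le t$ be the last moment that is not tall. Let $q$ be the number of cups of $v$ that, at time $t'$, hold at least $y$ and have stamps in bands $0,\dots,k$. Then $16q\le\overline W_{y-16}^k$, and at time $t'$ we have $W_y^k\le\overline W_y^{k-1}+q$. If $t'<t$, the next event pours at most $1$ and leaves a cup with at least $y+1$, so $q\ge1$. This event increases $W_y^k$ by at most $1$. By the claim, all later events up to time $t$ increase it by at most $2$ in total. So $W_y^k\le\overline W_y^{k-1}+4q$ at time $t$, which proves \eqref{eqn:halving}.

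By \eqref{eqn:growth}, $D_{k-1}\le D_k/2$. Induction on $s$ and $k$ using \eqref{eqn:halving} now gives $\overline W_{1+16s}^k\le2^{-s}D_k$ whenever $1+16s\le h$. Let $k$ be the current band of $v$. Then $W_h(v)=W_h^k$ by Lemma~\ref{lem:inv}(c), and $D_k\le3N\epsilon^{-13}c_{\ell(v)}$ by \eqref{eqn:growth}. The choice of $h$ gives $W_h(v)\le\epsilon c_{\ell(v)}$. Adding Lemma~\ref{lem:inv}(a) gives (S1).
\end{proof}

\subsection{Bounding the missing coins}\label{subsec:deficit}

Starved vertices may remain after an update, since the number of repairs is fixed. The next lemma shows that they do little harm.

\begin{lemma}\label{lem:deficit}
Condition (S2) holds after every update.
\end{lemma}

\begin{proof}
Fix $i\ge1$ and the end $t$ of an update. Let $t_0$ be the end of the last call to $\repair$ that began with no starved vertex in $V_i$, or the initial time if there is no such call. Every call after $t_0$ works on a vertex of $V_i$. So $V_{i-1}$ only grows between $t_0$ and $t$. Let $U$ be the set $V_{i-1}$ at time $t$.

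Define the \emph{deficit} $d(v)\defeq(c_{\ell(v)}-1-K(v))_+$. A vertex of level $j\ge1$ is starved exactly when $d(v)\ge1+R_{j-1}/N$. Call an edge \emph{steep} if the levels of its endpoints differ by at least $3$. For $e=uv$ with $\ell(u)\ge\ell(v)$, let
\[
\psi(e)\defeq\begin{cases}x_e(u)&\text{if $e$ is steep,}\\-\min(x_e(u),x_e(v))&\text{otherwise.}\end{cases}
\]
Note that $\psi(e)$ does not increase when $e$ ceases to be steep. Let $Z$ be the number of pairs $(e,v)$ with $v\in U$ that satisfy (B1). Only descents increase $Z$. Finally, put
\[
H\defeq\sum_{v\in V_i}d(v),\qquad M\defeq\sum_{v\in U}c_{\ell(v)},
\]
\[
\Phi\defeq2NH+\sum_{e\in E(U)}\psi(e)+Z+3\sum_{v\in U}r(v)-34M .
\]
Here $U$ is fixed, and everything else refers to the current state.

\medskip\noindent
\emph{Each call to $\repair$ after $t_0$ decreases $\Phi$ by at least $1$.} Let it work on $v$, of level $j\ge i$.
\begin{itemize}\itemsep=0pt
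\item Resetting $\lambda_e(v)$ decreases $Z$ by $1$.
\item A mint decreases $H$ by $1$, and increases $\psi(e)$ by at most $1$.
\item In a pull along $e=vu$, we have $\ell(u)\ge j$, so $e\in E(U)$. The sum $H$ does not grow. If $e$ is steep, $\psi(e)$ drops by $1$. Otherwise $\lambda_e(u)\le j+3$, so $x_e(u)>2x_e(v)$ by (B3). Both cups are dry, so $x_e(u)+x_e(v)>b-2\ge2$. These two inequalities give $x_e(u)\ge x_e(v)+2$, and again $\psi(e)$ drops by $1$.
\item A descent decreases $H$ by at least $R_{j-1}/N$, and $M$ by exactly this amount. It increases $Z$ by at most $K(v)$. An edge $e=vu$ becomes steep only if $\ell(u)=j+2$. Since $e$ does not block $v$, Lemma~\ref{lem:inv}(b) then gives $x_e(u)\le2x_e(v)$, so $\psi(e)$ grows by at most $3x_e(v)$. As $K(v)\le R_{j-1}/5$ and $N\ge34$, the change in $\Phi$ is at most
\[
-2R_{j-1}+4K(v)+34R_{j-1}/N\le-R_{j-1}/5\le-1 .
\]
\end{itemize}

\noindent
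\emph{Apart from its repairs, an update increases $\Phi$ by at most $6bN$.}
Removing an edge adds at most $2Nb+b$. For an insertion, only operations at vertices of $U$ matter. A mint outside a turn adds at most $1$. Steps (T1)--(T4) do not decrease $K(v)$, and add at most $5$.

A rise of $v$ from level $j$ does not increase $\Phi$. Indeed, $v$ had no room before the turn, so afterwards $d(v)\le R_j/N$, and $2NH$ grows by at most $2R_j$. If an edge $e$ becomes steep, then $v$ is its higher endpoint, so $\psi(e)$ grows by at most $2x_e(v)$. These increases total at most $2K(v)\le R_j$. Resetting $r(v)$ subtracts $3R_j$.

A packet causes at most $N+1$ turns, and at most one mint outside a turn. So each of the $b$ packets adds at most $5(N+1)+1\le6N$.

\medskip
Every update that starts after $t_0$ is thus paid for by its own repairs, and $\Phi(t)\le\Phi(t_0)$.

The call that ends at $t_0$ began with no starved vertex in $V_i$, and it moved at most one coin. So at time $t_0$, every $v\in V_i$ has $d(v)\le2+6c_{\ell(v)}/N$. At all times, $\sum_{e\in E(U)}|\psi(e)|$ and $Z$ are each at most $\sum_{v\in U}K(v)\le2M$, and $\sum_{v\in U}r(v)\le6M$. Therefore
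\[
\Phi(t_0)\le4N|U|+(12+2+2+18-34)M(t_0)=4N|U|,\qquad
\Phi(t)\ge2NH(t)-36M(t).
\]
At time $t$, this gives $H\le2|U|+18M/N$. Using $18/N\le\epsilon$ and $c_i\ge1/\epsilon$,
\[
\sum_{v\in V_i}K(v)\ge\sum_{v\in V_i}c_{\ell(v)}-3|U|-\frac{18M}{N}
\ge c_i|V_i|-\Big(3+\frac{18c_i}{N}\Big)|U|
\ge c_i\big(|V_i|-4\epsilon|U|\big). \qedhere
\]
\end{proof}

\subsection{Overall algorithm}\label{subsec:overall}

By Lemmas~\ref{lem:close}, \ref{lem:height} and~\ref{lem:deficit}, the state is sound after every update. This also bounds the levels. If $G$ has an edge, Theorem~\ref{thm:sound}(ii) applies to $j=L$, or else to $j=\phi-1$, where $\phi$ is the floor in $(L-P,L]$. With \eqref{eqn:growth}, we get
\begin{equation}\label{eqn:toplevel}
c_L\le2\epsilon^{-13}\,b\rho_G^* .
\end{equation}
Within one update, a level grows by $O(N)$, because there are at most $b(N+1)$ turns and $R_j\ge5b/8$. So all levels stay below some $\Lambda=O(N\log(n/\epsilon))=O(N^2)$.

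\begin{lemma}\label{lem:time}
The operations $\mathtt{insert}$ and $\mathtt{delete}$ take $O(bP)$ worst-case time. Within this time, we can maintain $L$, all sizes $|V_i|$, and an array of the vertices in which every $V_i$ is a prefix.
\end{lemma}

\begin{proof}
We first count steps. A packet causes at most $N+1$ turns. When it hops from $v$ to $u$, the stamp of the chosen cup lies in the band of $v$ and is at most $\ell(u)$. So the packet stays in one band until it stops. Each hop lowers the level of its position, and each turn raises that level by at most $1$. Hence it makes at most $2P+N+1$ hops. An update therefore has $O(bP)$ steps of $\route$, and $6bN$ calls to $\repair$. We implement each of these in $O(1)$ time.

All amounts are multiples of $1/N$, and are stored as integers. Each edge has a record, which is found in a balanced search tree once per update. Each coin is doubly linked into its queue, and into a list for its edge and owner. So removing an edge takes $O(b+\log n)$ time.

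\emph{Fullest cups.} For each vertex and band, we keep the wet cups in $h+1$ buckets according to $\min(\lfloor\delta_e(v)\rfloor,h+1)$. A mask of $O(\log N)$ bits marks the nonempty buckets. Its highest set bit is found by $O(1)$ lookups in a table of size $O(N)$.

\emph{Blocking edges.} Each alternative in (B1)--(B3) consists of a condition on the record of $e$, and an upper bound on $\ell(v)$ read from that record. So $e$ blocks $v$ exactly when $\ell(v)\le\theta_e(v)$, for an integer $\theta_e(v)\ge-1$ that we recompute whenever the record changes. The vertex $v$ keeps its edges in an array of buckets indexed by $\theta_e(v)$. It also keeps a doubly linked list of the nonempty buckets of index at least $\ell(v)$. A change of level adds or removes at most one bucket.

\emph{Starved vertices.} These are kept in buckets by level, with the nonempty buckets in a sorted doubly linked list. A packet never makes a vertex starved, since only vertices without room rise. A repair at $v$ adds a vertex only to a bucket of index at least $\ell(v)-1$, and the place of this bucket is found in $O(1)$ time from the top of the list. Removing an edge adds at most two vertices. We find their places in $O(\sqrt\Lambda)=O(N)$ time, using a count of starved vertices for each block of $\lceil\sqrt\Lambda\rceil$ levels.

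\emph{Level sets.} The array lists the vertices by decreasing level. A change of level is one swap, together with a change to one of the sizes $|V_i|$.
\end{proof}

We can now prove the main theorem.

\thmdynamic*

\begin{proof}
Run two copies of the data structure, one for each set of floors. If $G$ has no edge, answer $0$ and report any single vertex. Otherwise, after each update, let $j$ be the smaller of the two values of $L$. By Theorem~\ref{thm:sound}(i), $j\ge J$ and $b\rho_G^*\le(1+4\epsilon)c_j$.

The interval $(j-P,j]$ contains only one multiple of $P$, so in at least one copy it contains no floor. In this copy, find an index $i$ as in Theorem~\ref{thm:sound}(ii), which takes $O(J)$ time. Store $i$ and the value $\rho_{\mathsf{out}}=(1-100\epsilon)c_j/b$. Then
\[
(1-104\epsilon)\rho_G^*\le\rho_{\mathsf{out}}\le\rho_G(V_{i-7})\le\rho_G^* .
\]
A value query returns $\rho_{\mathsf{out}}$, and a subgraph query lists the prefix $V_{i-7}$. By Lemma~\ref{lem:time}, an update takes time
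\[
O(bP)=O\big(\epsilon^{-1}\log N\cdot N\log(1/\epsilon)\big),
\]
which is the stated bound.
\end{proof}

\section{Logarithmic Time for Dense Graphs}\label{sec:dense}

The factor $\log\log n$ arises because each edge must be heavy enough to tolerate water of height $h$. When the density is large, each vertex can tolerate $O(\log n)$ water in total. A single cup game on all vertices, in the style of \cite{BB20}, is then enough.

We use one copy with no floors, and set $b=4$ and $c_0=1/\epsilon$. Let $\omega(v)\defeq\sum_{e\ni v}\delta_e(v)$. All amounts of water will be integers. To insert $e$, pour $4$ into the cup of an endpoint of minimum level, perform $4N$ greedy steps, and call $\repair$ $6bN$ times. Deletions are unchanged.

\begin{tcolorbox}
\textbf{Greedy step.} Let $u$ maximize $\omega(u)$. If $\omega(u)=0$, do nothing. Otherwise remove one unit from a wet cup $(e,u)$, and pour it into $(e,v)$, where $v$ is an endpoint of $e$ of minimum level. If $v$ has room, mint from $(e,v)$. If not, call $\turn(v,e)$.
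\end{tcolorbox}

The proofs of Lemmas~\ref{lem:inv}, \ref{lem:close} and~\ref{lem:deficit} apply as before. From the parameters, they need only $b\ge4$ and $c_0\ge1/\epsilon$. From $\route$, they need three facts:
\begin{itemize}\itemsep=0pt
\item a vertex mints or increases its share only on edges of which it is an endpoint of minimum level;
\item turns happen only at vertices without room;
\item an insertion adds at most $6bN$ to $\Phi$.
\end{itemize}
The first two clearly still hold, and the third holds because a greedy step adds at most $5$. So (S2) and (S3) hold. The proof of Theorem~\ref{thm:sound}(ii) does not use (S1), so that part holds too. The next lemma replaces (S1).

\begin{lemma}\label{lem:global}
At all times between steps, every vertex has $\omega(v)\le2\log_2n+14$.
\end{lemma}

\begin{proof}
Let $z(v)\defeq\omega(v)-a_0(v)/N$. For an integer $y\ge0$, let $Y_y\defeq\sum_v(z(v)-y)_+$, and let $\overline Y_y$ be its supremum over time. Repairs and edge removals do not increase $Y_y$. A greedy step that moves water lowers $z(u)$ by $1$, and then raises $z(v)$ by at most $1-1/N$. So if $\omega(u)\ge y+2$, it decreases $Y_y$ by at least $1/N$.

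Fix a time $t$. Consider the last greedy step before $t$ that began with $\omega(v)\le y+1$ for all $v$. Let $q$ be the number of vertices with $z(v)>y$ at its start, so that $Y_y\le q$ then. If there is no such step, use the initial time and $q=0$. The step adds at most $1$ to $Y_y$. Each later insertion adds at most $4$, and its $4N$ greedy steps subtract at least $4$. Hence $Y_y\le q+5$ at time $t$.

We have $q\le n$, and $q\le\overline Y_{y-2}/2$ for $y\ge2$. By induction, $\overline Y_{2s}\le2^{-s}n+10$. For $s=\lceil\log_2n\rceil$, this gives $z(v)\le2s+11$, and so $\omega(v)\le2s+12$.
\end{proof}

\thmdense*

\begin{proof}
Each $\omega(v)$ changes by $O(1)$ at a time. So buckets with a pointer to the maximum implement a greedy step in $O(1)$ time. If $L\ge J$, then Theorem~\ref{thm:sound}(ii) with $j=L$ gives a set of density at least $(1-100\epsilon)c_L/4$. In particular, the levels remain $O(N\log(n/\epsilon))$, and the structures of Lemma~\ref{lem:time} give update time $O(N)$.

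Adding up the shares in a densest set, and using Lemmas~\ref{lem:inv}(a) and~\ref{lem:global},
\[
4\rho_G^*\le(1+2\epsilon)c_L+2\log_2n+14 .
\]
Suppose that $\rho_G^*\ge C\epsilon^{-1}\log n$ for a large constant $C$. Then $c_L\ge4(1-3\epsilon)\rho_G^*>2c_0$, so $L\ge J$. The set above, and the value $(1-100\epsilon)c_L/4$, are therefore $(1-103\epsilon)$-approximate.
\end{proof}

\section{Low Out-degree Orientations}\label{sec:orient}

The \emph{arboricity} $\alpha$ of $G$ is the least number of forests that cover $E$. A forest has fewer than $|S|$ edges inside any nonempty set $S$, so $\rho_G^*\le\alpha$.

\thmorient*

\begin{proof}
Run one copy of the data structure of Section~\ref{sec:dynamic}, with $\epsilon=1/200$. Orient each edge away from an endpoint whose share is at least $b/2$. Every edge oriented away from $v$ contributes at least $b/2-h\ge b/4$ to $K(v)+W_h(v)$. By (S1) and \eqref{eqn:toplevel}, the out-degree of $v$ is at most
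\[
4(1+3\epsilon)c_L/b=O(\rho_G^*)=O(\alpha).
\]
Each step changes the shares of $O(1)$ edges. We list these edges, and reorient them as needed at the end of the update. By Lemma~\ref{lem:time}, the total time is $O(bP)=O(\log n\log\log n)$.
\end{proof}

\end{document}
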